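\documentclass[11pt,a4paper]{article}
\usepackage[T1]{fontenc}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=2.6cm]{geometry}
\usepackage[colorlinks=true,allcolors=blue]{hyperref}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem*{defn}{Definition}
\newtheorem{rem}[thm]{Remark}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\fM}{\mathfrak{M}}
\newcommand{\fE}{\mathfrak{E}}
\newcommand{\pH}{{}^{\mathfrak p}\mathcal{H}}
\newcommand{\IH}{\mathit{IH}}
\newcommand{\st}{\mathrm{st}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Hom}{Hom}
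\DeclareMathOperator{\im}{im}
\DeclareMathOperator{\Out}{out}
\DeclareMathOperator{\In}{in}

\title{Twisted Traces of Chow--Hall Algebras\\ and a Product on Intersection Cohomology}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that the intersection complex of a moduli space of semi-stable quiver representations, for a generic stability, is a commutative algebra in the derived category. The same holds for moduli of semi-stable vector bundles on a curve. The resulting ring structure on intersection cohomology is the quotient of the semi-stable Hall algebra by twisted commutators. For an arbitrary quiver, this gives generators and relations for a ring whose Hilbert series is the quantized Donaldson--Thomas invariant. The rings belonging to the different stabilities are flat limits of a single family. For complete bipartite quivers, this family consists of coordinate rings of schemes of rational curves on a surface.
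\end{abstract}

\section{Introduction}

Kontsevich and Soibelman \cite{KS} attach to a quiver a convolution algebra on the equivariant cohomology of its representation spaces, the Cohomological Hall algebra (CoHa). Quantized Donaldson--Thomas invariants are extracted from its graded dimension. For a symmetric quiver the CoHa is free super-commutative \cite{Ef}, and the invariants count its generators. Franzen and Reineke \cite{FR} replace cohomology by Chow groups, obtaining the semi-stable Chow--Hall algebra (ChowHa), and show that the generators in each dimension vector form a ring. This is the Chow ring of the moduli space of stable representations, and its relations are the Hall products.

For a general quiver with a generic stability, the invariants are the intersection Betti numbers of the moduli spaces of semi-stable representations \cite{MR}, and there is a PBW theorem \cite{DM}; see \cite{Dav} for a survey. But the ring and its presentation are lost. Intersection cohomology has no product in general. Moreover, the semi-stable ChowHa is no longer super-commutative, as is observed in \cite{FR} for the Kronecker quiver, and dividing by all Hall products removes too much. For the three-arrow Kronecker quiver and dimension vector $(2,2)$, the Donaldson--Thomas invariant is the Poincar\'e polynomial of $\mathbb P^5$, while the Chow ring of the stable locus is one-dimensional.

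In this paper we restore the ring, for all quivers. We divide the semi-stable ChowHa in dimension vector $d$ not by products but by the \emph{twisted commutators}
$$f*g-t^p\,g*f,\qquad f\text{ of dimension vector }p,\quad g\text{ of dimension vector }d-p.$$
Here $t$ is a character of the lattice of dimension vectors which is trivial on $d$ and avoids finitely many explicit resonances. We call the quotient the twisted trace. Our results are as follows.

The twisted trace is isomorphic to the intersection cohomology of the moduli space of semi-stable representations. In fact the intersection complex itself becomes a commutative algebra in the derived category, as it would if the moduli space had a small resolution (Theorem \ref{t:main}). The product extends the action of ordinary cohomology and induces the intersection pairing. So for an acyclic quiver, every non-zero quantized Donaldson--Thomas invariant is the Hilbert series of a Poincar\'e duality algebra with the hard Lefschetz property (Corollary \ref{c:ring}). For a symmetric quiver we recover the ring of \cite{FR}.

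The same proof gives a product on the intersection cohomology of the moduli space of semi-stable vector bundles on a curve, in every rank and degree (Theorem \ref{t:curves}). It depends only on a primitive root of unity, and the ring is generated by the Atiyah--Bott classes.

For quivers we obtain explicit generators and relations (Theorem \ref{t:taut}). We then show that the rings for all generic stabilities are flat limits of the twisted trace of the full ChowHa (Theorem \ref{t:flat}). Thus the numerical Donaldson--Thomas invariants in all chambers count solutions of one system of equations, sorted by their valuations. For a complete bipartite quiver, the solutions are rational curves on the surfaces of the tropical vertex \cite{GPS} (Theorem \ref{t:rational}). The equality of quiver invariants and curve counts is known from comparisons of generating series \cite{GP,RW,Bo}. Here the intersection cohomology of the quiver moduli space appears as the associated graded of the ring of functions on the scheme of curves.

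The main external input is the sheaf-theoretic PBW theorem of Davison and Meinhardt \cite{DM}. We combine it with a computation of twisted Hochschild homology, the tautological presentation of \cite{FR}, and Gr\"obner degenerations of lattice ideals.

Several earlier ideas are close to ours. Kiem \cite{Ki} realizes the intersection cohomology of certain quotients as a subspace of equivariant cohomology, and Jeffrey, Kiem, Kirwan and Woolf \cite{JKKW} compute the intersection pairing in these terms. This subspace is not a subring in general; we exhibit an ideal complementary to it. For thin dimension vectors our relations are those of Batyrev \cite{Ba}, and the dependence on $t$ is that of Ruan's quantum corrected product on a small resolution \cite{Ru}. McBreen and Proudfoot \cite{MP} propose to obtain ring structures on the intersection cohomology of symplectic singularities from quantum cohomology. Twisted traces of a different algebra enter the quantum Hikita conjecture \cite{KMP,DKK}. Finally, the equations of Proposition \ref{p:bethe} are Bethe equations in the sense of \cite{NS}, which are expected to describe quantum cohomology. We neither use nor prove that identification, and we do not compare our schemes of curves with virtual classes.

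Sections \ref{s:reminder} and \ref{s:dt} collect the known results that we need. Section \ref{s:trace} defines the twisted trace, and Section \ref{s:product} proves the main theorem. Vector bundles are treated in Section \ref{s:curves}. The presentation is derived in Section \ref{s:taut}, and the stability is varied in Section \ref{s:flat}. Section \ref{s:examples} contains examples, including the rational curves.

\section{A Reminder on Quivers and the Semi-Stable ChowHa}\label{s:reminder}

Varieties are complex and cohomology has complex coefficients. Let $Q$ be a finite quiver with $a_{ij}$ arrows from $i$ to $j$. Its Euler form and the anti-symmetrization are
$$\chi(p,e)=\sum_i p_ie_i-\sum_{i,j}a_{ij}p_ie_j,\qquad \langle p,e\rangle=\chi(p,e)-\chi(e,p).$$
We fix a dimension vector $d\neq0$ and a linear form $\theta:\Z^{Q_0}\to\Z$ with $\theta(d)=0$. Put
$$\Gamma=\{p\mid 0\le p\le d,\ \theta(p)=0\}.$$
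A representation of dimension vector $p\in\Gamma$ is \textbf{semi-stable} if $\theta\le0$ on the dimension vectors of its subrepresentations. It is \textbf{stable} if it is non-zero and $\theta<0$ on all its proper non-zero subrepresentations. We call $\theta$ \textbf{generic} if $\langle p,e\rangle=0$ for all $p,e\in\Gamma$. This holds for all $\theta$ outside finitely many hyperplanes, and for all $\theta$ if $Q$ is symmetric.

For $p\in\Gamma$, let $\fM_p$ be the smooth stack of semi-stable representations and $\pi_p:\fM_p\to M_p$ the map to the moduli space. The stable locus $M_p^{\st}$ is empty or smooth and dense, of dimension $N_p=1-\chi(p,p)$. If $Q$ is acyclic, then $M_p$ is projective. We write $\cA^\theta_p=H^*(\fM_p)$. By \cite[Sect.~5]{FR}, this is also the Chow ring of $\fM_p$ with complex coefficients. For $\theta=0$ we write $\cA_p$, and $\cA=\bigoplus_p\cA_p$ is the ChowHa of $Q$.

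Let $\fE_{p,e}$ be the stack of short exact sequences of semi-stable representations with sub-object of dimension vector $p$ and quotient of dimension vector $e$. In the correspondence
\begin{equation}\label{e:hecke}
\fM_p\times\fM_e\xleftarrow{\ \mathrm{pr}\ }\fE_{p,e}\xrightarrow{\ \mathrm{ev}\ }\fM_{p+e}
\end{equation}
the map $\mathrm{pr}$ is a vector bundle stack, and $\mathrm{ev}$ is proper and representable. The Hall product is $f*g=\mathrm{ev}_*\mathrm{pr}^*(f\boxtimes g)$. It raises degrees by $-2\chi(p,e)$.

\begin{thm}[{\cite[Sect.~8]{FR}}]\label{t:FR}
The restriction maps $\cA_p\to\cA^\theta_p$, for $p\in\Gamma$, are surjective and compatible with Hall products. The kernel of $\cA_d\to\cA_d^\theta$ is the sum of the subspaces $\cA_p*\cA_{d-p}$ with $\theta(p)>0$.
\end{thm}

\section{Donaldson--Thomas Invariants and Intersection Complexes}\label{s:dt}

Assume that $\theta$ is generic. The direct sum maps $\oplus:M_p\times M_e\to M_{p+e}$ are finite. Hence the product $F\boxplus G=\oplus_*(F\boxtimes G)$ of constructible complexes is exact for the perverse t-structure. We equip it with the symmetry which is $(-1)^{\chi(p,e)}$ times the geometric one.

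Put $K_p=R\pi_{p*}\C$. The correspondence \eqref{e:hecke} defines associative morphisms
$$m_{p,e}:K_p\boxplus K_e\to K_{p+e}[-2\chi(p,e)]$$
which induce the Hall product. Since $\chi$ is symmetric on $\Gamma$, the shift does not depend on the order of the factors, and we suppress it from now on.

Let $u\in H^2(\fM_p)$ be the first Chern class of the sum of the tautological bundles. It defines a morphism $u:K_p[-2]\to K_p$. For $p\ne0$, let $\cI_p$ be the intersection complex of $M_p$, shifted so that it restricts to $\C$ on $M_p^{\st}$. If there are no stable representations, put $\cI_p=0$.

We call a complex \textbf{semisimple} if it is bounded below and is a direct sum of shifted simple perverse sheaves of geometric origin, with finitely many summands in each perverse degree. The product $\boxplus$ preserves this class. We write $\pH$ for the total perverse cohomology, regarded as a graded perverse sheaf.

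\begin{thm}[{\cite{MR}, \cite[Thms.~A and C]{DM}}]\label{t:DM}
Let $\theta$ be generic.
\begin{enumerate}
\item The complexes $K_p$ are semisimple. For $p\neq0$, the perverse truncation ${}^{\mathfrak p}\tau_{\le N_p}K_p$ is $\cI_p$. We denote its inclusion by $\iota:\cI_p\to K_p$.
\item Let $V_p=\bigoplus_{k\ge0}\cI_p[-2k]$, mapped to $K_p$ by the morphisms $u^k\iota$. In all degrees $p\in\Gamma$, the algebra $\bigoplus_p\pH(K_p)$ is commutative for the above symmetry, and the induced map
$$\Sym_{\boxplus}\Big(\bigoplus_{p\neq0}\pH(V_p)\Big)\to\bigoplus_p\pH(K_p)$$
is an isomorphism of algebras.
\end{enumerate}
\end{thm}

In \cite{DM} genericity is imposed on all dimension vectors of the given slope. To reduce to that case, perturb $\theta$ to a real linear form whose rational kernel is the span of $\Gamma$. This changes nothing in degrees $\le d$.

It follows from the theorem that the quantized Donaldson--Thomas invariant, normalized as in \cite[Sect.~3]{FR}, is
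$$\tilde\Omega^\theta_d(q)=\sum_j\dim H^{2j}(M_d,\cI_d)\,q^j .$$
We stress that the commutativity in (2) holds only on perverse cohomology. It fails for the morphisms $m_{p,e}$ themselves.

\section{The Twisted Trace}\label{s:trace}

Let $\mathbb T_d$ be the group of all $t\in(\C^\times)^{Q_0}$ with $t^d=1$.

\begin{defn}
For $t\in\mathbb T_d$, the \textbf{twisted trace} $\cB_d^\theta(t)$ is the quotient of $\cA_d^\theta$ by $u\cA^\theta_d$ and by the span of the elements
$$f*g-t^p\,g*f,\qquad f\in\cA^\theta_p,\quad g\in\cA^\theta_{d-p},\quad p\in\Gamma\setminus\{0,d\}.$$
For $\theta=0$ we write $\cB_d(t)$. We call $t$ \textbf{regular} for $\theta$ if $t^p\neq(-1)^{\chi(p,d-p)}$ for all $p\in\Gamma\setminus\{0,d\}$.
\end{defn}

Dividing by $u$ removes the contribution of the scalar automorphisms.

Suppose that $\theta$ is generic. Then $\chi(p,p)$ is additive modulo $2$ on the lattice spanned by $\Gamma$, so
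\begin{equation}\label{e:sigma}
\sigma^p=(-1)^{\chi(p,d-p)}t^p
\end{equation}
is a character of this lattice with $\sigma^d=1$. Regularity means that $\sigma^p\neq1$ for $p\in\Gamma\setminus\{0,d\}$. Regular elements exist. Indeed, let $n$ be the greatest common divisor of the $d_i$, and take $\sigma$ general among the characters for which $\sigma^{d/n}$ is a given primitive $n$-th root of unity.

The twisted commutators are induced by the morphism
$$c=\sum_p\big(m_{p,d-p}-t^p\,m_{d-p,p}\circ\mathrm{sw}\big):\ \bigoplus_{p\in\Gamma\setminus\{0,d\}}K_p\boxplus K_{d-p}\longrightarrow K_d,$$
where $\mathrm{sw}$ is the geometric symmetry. The cup product makes $K_d$ a commutative algebra for the ordinary tensor product on $M_d$. It acts on $K_p\boxplus K_{d-p}$ by pull-back along the direct sum map of stacks.

\begin{lem}\label{l:linear}
The morphism $c$ is $K_d$-linear. In particular, $\cB^\theta_d(t)$ is a quotient ring of $\cA_d^\theta$ for the cup product.
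\end{lem}

\begin{proof}
Push-forward along $\mathrm{ev}$ is linear by the projection formula. Pull-back along $\mathrm{pr}$ is inverse to restriction to split extensions. The latter is linear, because $\mathrm{ev}$ restricts to the direct sum map on split extensions. Hence $m_{p,e}$ is linear. So is $\mathrm{sw}$, since the direct sum is commutative.
\end{proof}

The same argument shows that $\cB_d^\theta(t)$ is a ring for non-generic $\theta$. In that case it need not be graded.

\section{The Product on the Intersection Complex}\label{s:product}

\begin{thm}\label{t:main}
Let $Q$ be any quiver, $\theta$ generic and $t$ regular.
\begin{enumerate}
\item There is a unique morphism $\rho:K_d\to\cI_d$ with $\rho\iota=\mathrm{id}$, $\rho c=0$ and $\rho u=0$.
\item There is a unique structure of commutative, associative, unital algebra on $\cI_d$ in the derived category of $M_d$ for which $\rho$ is a morphism of algebras.
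\item The morphism $\rho$ induces an isomorphism of graded rings
$$\cB_d^\theta(t)\cong H^*(M_d,\cI_d).$$
The right-hand side is $\IH^*(M_d)$ if a stable representation exists, and zero otherwise.
\end{enumerate}
\end{thm}

It is easy to see that $V_d$ spans $K_d$ modulo twisted commutators. The point is that the failure of commutativity produces no further relations. We prove this with the first terms of the twisted Hochschild complex.

Let $K=\bigoplus_{p\in\Gamma}K_p$, with unit $K_0$, and let $C_k$ be the degree $d$ part of $K^{\boxplus(k+1)}$. We write morphisms as formulas in elements. Here $|f|$ is the dimension vector of $f$, and every reordering of letters stands for the symmetry fixed in Section \ref{s:dt}. With $\sigma$ as in \eqref{e:sigma}, define $b_2:C_2\to C_1$ and $b_1:C_1\to C_0=K_d$ by
\begin{align*}
b_1(f\otimes g)&=fg-\sigma^{-|g|}gf,\\
b_2(f\otimes g\otimes h)&=fg\otimes h-f\otimes gh+\sigma^{-|h|}hf\otimes g .
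\end{align*}
Associativity gives $b_1b_2=0$. Since $\sigma^d=1$, the morphism $b_1$ vanishes on the summands $K_0\boxplus K_d$ and $K_d\boxplus K_0$, and it equals $c$ on the others.

\begin{lem}\label{l:HH}
On total perverse cohomology we have
$$\pH(K_d)=\pH(V_d)\oplus\im\pH(b_1),\qquad \ker\pH(b_1)=\im\pH(b_2)+1\otimes\pH(V_d).$$
\end{lem}

\begin{proof}
Within this proof, write $V$ for $\bigoplus_p\pH(V_p)$, and $V'$ for its part in degrees $p\neq d$. By Theorem \ref{t:DM}, the algebra $\pH(K)$ is $S=\Sym(V)$. As $S$ is commutative,
$$b_1(f\otimes g)=(1-\sigma^{-|g|})fg .$$
By regularity the scalar is non-zero unless $|g|\in\{0,d\}$. So the image of $b_1$ is the decomposable part of $S_d$, which proves the first equality.

For the second, note that $b_2(f\otimes1\otimes1)=f\otimes 1$, and that $b_2$ expresses $f\otimes gh$ by terms with second factor $g$ or $h$. So $S\otimes S$ is the sum of $\im b_2$ and $S\otimes V$. The degree $d$ part of $S\otimes V$ is
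$$(1\otimes V_d)\oplus(\Sym(V')\otimes V')_d .$$
The first summand is killed by $b_1$. On the second we have $b_1(f\otimes v)=f\varphi(v)$, where $\varphi(v)=(1-\sigma^{-|v|})v$ is an automorphism of $V'$.

The Koszul complex of $\Sym(V')$ is exact in positive degrees; the usual homotopy works in any $\C$-linear symmetric monoidal abelian category. So the kernel of $b_1$ on the second summand is the image of
$$f\otimes w\otimes v\longmapsto f\varphi(w)\otimes v-f\varphi(v)\otimes w .$$
Expanding the definition of $b_2$ shows that this expression equals $b_2(f\otimes w\otimes v-f\otimes v\otimes w)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:main}]
We use the following observation. Let $\phi:A\to B$ be a morphism of semisimple complexes. Decompose $A$ into its shifted perverse cohomology sheaves and choose complements to the kernels of $\pH(\phi)$. This gives a direct summand $Z$ of $A$ such that $\pH(Z)$ maps isomorphically onto $\im\pH(\phi)$. If $\pH(\phi)$ is surjective, then $\phi|_Z$ is an isomorphism, so $\phi$ is a split epimorphism.

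Choose such a summand $Z\subset C_1$ for $b_1$. By the first part of Lemma \ref{l:HH}, the morphism
\begin{equation}\label{e:split}
V_d\oplus Z\longrightarrow K_d
\end{equation}
is an isomorphism on perverse cohomology, hence an isomorphism. Let $\rho':K_d\to V_d$ be the resulting projection.

We claim that $\rho'b_1=0$. By the second part of Lemma \ref{l:HH}, the morphism
$$Z\oplus C_2\oplus(1\otimes V_d)\longrightarrow C_1$$
is surjective on perverse cohomology, so it is a split epimorphism. Now $\rho'b_1$ vanishes on $Z$ by construction. It vanishes on $C_2$ because $b_1b_2=0$, and on $1\otimes V_d$ because $b_1$ does. This proves the claim.

Let $\rho$ be the composite of $\rho'$ with the projection $V_d\to\cI_d$. Then $\rho\iota=\mathrm{id}$ and $\rho c=0$. To see that $\rho u=0$, use \eqref{e:split}. The morphism $u$ maps $V_d$ into its summands with $k\geq1$, and it commutes with $c$ by Lemma \ref{l:linear}.

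Let $J=\bigoplus_{k\ge1}\cI_d[-2k]\oplus Z$, so that $K_d=\cI_d\oplus J$ and $\rho$ is the projection along $J$. Let
$$\gamma=(c,u):L\to K_d$$
be the sum of $c$ and $u$, where $L$ is the direct sum of their sources. We have shown that $\rho\gamma=0$, and the inclusion of $J$ factors through $\gamma$. This gives the uniqueness in (1). It also shows that the kernel of $\rho$ on global cohomology is the image of $\gamma$. By the K\"unneth formula, this image is exactly the subspace by which $\cA_d^\theta$ is divided to obtain $\cB_d^\theta(t)$. So we have (3) as an isomorphism of graded vector spaces.

Finally, let $\mu:K_d\otimes K_d\to K_d$ be the cup product. Since $\gamma$ is $K_d$-linear, $\mu(\mathrm{id}\otimes\gamma)$ factors through $\gamma$. Thus $\rho\mu$ vanishes on $K_d\otimes J$, and by commutativity on $J\otimes K_d$. Therefore
$$\rho\mu=\bar\mu(\rho\otimes\rho)$$
for a unique morphism $\bar\mu:\cI_d\otimes\cI_d\to\cI_d$. All tensor powers of $\rho$ are split epimorphisms. So $\bar\mu$ inherits commutativity, associativity and the unit from $\mu$. This proves (2), and it shows that the isomorphism in (3) is multiplicative.
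\end{proof}

If the entries of $t$ lie in a subfield of $\C$, then the whole construction is defined over that subfield.

\begin{cor}\label{c:ring}
In the situation of Theorem \ref{t:main}, suppose that a stable representation exists.
\begin{enumerate}
\item The ring $\IH^*(M_d)$ is generated by the Chern classes of the tautological bundles. Its Hilbert series is $\tilde\Omega_d^\theta(q)$.
\item The natural maps $H^*(M_d)\to\IH^*(M_d)\to H^*(M_d^{\st})$ are ring homomorphisms, and the first induces the usual module structure.
\item If $M_d$ is projective, then $(a,b)\mapsto\int ab$ is the intersection pairing. So $\IH^*(M_d)$ is a Poincar\'e duality algebra, in which every ample class has the hard Lefschetz property.
\item If $Q$ is symmetric, the ring does not depend on $t$ and is the Chow ring of $M_d^{\st}$.
\end{enumerate}
\end{cor}

\begin{proof}
Part (1) follows from Theorem \ref{t:FR}.

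Over $M_d^{\st}$ we have $K_d=\C[u]$ and $c=0$, so there $\bar\mu$ is the product of the constant sheaf. A morphism $\C\to\cI_d$ is determined by its restriction to $M_d^{\st}$. Hence the unit is the canonical morphism, and (2) follows.

Let $\omega$ be the dualizing complex of $M_d$. We have
$$\Hom(\cI_d\otimes\cI_d,\omega[-2N_d])=\Hom(\cI_d,\cI_d)=\C,$$
and such a morphism is also determined on $M_d^{\st}$. So the composite of $\bar\mu$ with the canonical morphism $\cI_d\to\omega[-2N_d]$ is the duality pairing. With (2) and the hard Lefschetz theorem for intersection cohomology, this gives (3).

For a symmetric quiver we have $f*g=(-1)^{\chi(p,e)}g*f$. The twisted commutators are then non-zero multiples of the Hall products, and (4) follows from \cite[Sect.~9]{FR}.
\end{proof}

\section{Vector Bundles on a Curve}\label{s:curves}

Let $C$ be a smooth projective curve of genus $g\ge2$. Let $d=(r,k)$ consist of a rank $r\ge 1$ and a degree $k$, and put $n=\gcd(r,k)$. Let $\Gamma$ be the set of multiples of $d/n$ between $0$ and $d$.

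For $p\in\Gamma$, let $\pi_p:\fM_p\to M_p$ be the map from the stack of semi-stable bundles of class $p$ to their moduli space. On $\Gamma$ the Euler form is $(1-g)$ times the product of the ranks, so it is symmetric. Let $u$ be the first Chern class of the universal bundle restricted to a point of $C$. The correspondences \eqref{e:hecke} and the morphisms $m_{p,e}$ and $c$ are defined as before. There are now odd cohomology classes, so on cohomology $\mathrm{sw}$ includes the Koszul sign.

Theorem \ref{t:DM} holds verbatim in this setting. The identification of the Donaldson--Thomas sheaves with intersection complexes is due to Meinhardt \cite{Me}, semisimplicity is a case of \cite{Kin}, and the PBW statement is a case of the integrality theorem for smooth symmetric stacks in \cite{BDIKP}. Locally on $M_p$, these are the statements for the Ext-quiver of a polystable bundle, which is symmetric.

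By \eqref{e:sigma}, regular characters $t$ correspond to primitive $n$-th roots of unity $\zeta=\sigma^{d/n}$.

\begin{thm}\label{t:curves}
Every primitive $n$-th root of unity $\zeta$ determines a structure of commutative algebra on the intersection complex of $M_d$, defined over $\Q(\zeta)$. The ring $\IH^*(M_d)$ is the quotient of $H^*(\fM_d)$ by $u$ and the twisted commutators. It is generated by the Atiyah--Bott classes, it is an algebra over $H^*(M_d)$, and its product induces the intersection pairing.
\end{thm}

\begin{proof}
The proofs of Lemma \ref{l:linear}, Theorem \ref{t:main} and parts (2) and (3) of Corollary \ref{c:ring} use only \eqref{e:hecke} and Theorem \ref{t:DM}. The ring $H^*(\fM_d)$ is generated by the K\"unneth components of the Chern classes of the universal bundle \cite{AB}.
\end{proof}

For $n=2$, for instance in rank two and even degree, there is no choice to make and the product is defined over $\Q$.

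\section{Tautological Presentation of Intersection Cohomology}\label{s:taut}

We return to quivers. Let $X=\{(i,r)\mid i\in Q_0,\ 1\le r\le d_i\}$ and $W=\prod_iS_{d_i}$. Put
$$S=\C[x_v\mid v\in X]\Big/\Big(\sum_vx_v\Big),$$
so that $S^W=\cA_d/u\cA_d$.

Let $\hat Q$ be the quiver with vertex set $X$ and with $a_{ij}$ arrows from $(i,r)$ to $(j,s)$ whenever these two vertices are distinct. To an arrow $a:v\to v'$ of $\hat Q$ we attach the linear form $y_a=x_{v'}-x_v$. A subset $I\subset X$ has a dimension vector $p$, and we write $\theta(I)$ and $t^I$ for $\theta(p)$ and $t^p$. Define
$$\Out(I)=\prod_{a\text{ leaving }I}y_a,\qquad \In(I)=\prod_{a\text{ entering }I}y_a,\qquad D(I)=\prod_{(i,r)\in I,\ (i,s)\notin I}(x_{i,s}-x_{i,r}).$$

Let $h=(h_I)$ be a $W$-equivariant family of polynomials, indexed by the subsets of dimension vector $p$. For $f\in\cA_p$ and $g\in\cA_{d-p}$, we call the polynomial
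$$\mathrm{Sh}(f,g;h)=\sum_I f(x_I)\,g(x_{X\setminus I})\,\frac{h_I}{D(I)}$$
a \textbf{shuffle} of $h$. The formula of \cite[Thm.~2]{KS} says that $f*g=\mathrm{Sh}(f,g;\Out)$.

Put $\tau_i=(-1)^{d_i-1}t_i$; then $\tau^d=1$. We have $D(X\setminus I)=\prod_i(-1)^{p_i(d_i-1)}D(I)$, and therefore
\begin{equation}\label{e:comm}
f*g-t^p\,g*f=\mathrm{Sh}\big(f,g;\ \Out(I)-\tau^I\In(I)\big).
\end{equation}

\begin{thm}\label{t:taut}
For non-empty proper subsets $I\subset X$ with $\theta(I)\ge0$, put
$$h_I=\begin{cases}\Out(I),&\theta(I)>0,\\ \Out(I)-\tau^I\In(I),&\theta(I)=0.\end{cases}$$
Then $\cB^\theta_d(t)$ is the quotient of $S^W$ by the span of all shuffles of $h$. If $\theta$ is generic, $t$ is regular and a stable representation exists, this is a presentation of the ring $\IH^*(M_d)$.
\end{thm}

\begin{proof}
Combine Theorem \ref{t:FR}, formula \eqref{e:comm} and Theorem \ref{t:main}.
\end{proof}

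As in \cite{ES}, such quotients are anti-invariant parts of quotients of $S$. Let $\Delta$ be the product of the Vandermonde determinants at all vertices.

\begin{lem}\label{l:abel}
Let $(h_I)$ be a $W$-equivariant family in $S$, or in $S\otimes R$ for a commutative $\C$-algebra $R$. Multiplication by $\Delta$ identifies the quotient of the invariants by the shuffles of $h$ with the anti-invariant part of the quotient by the ideal $(h_I)$.
\end{lem}

\begin{proof}
The anti-invariants of $S$ are $\Delta S^W$. Those of the ideal are spanned by the anti-symmetrizations of the elements $Fh_I$. Anti-symmetrize first over the stabilizer of $I$, which fixes $h_I$. This replaces $F$ by $\Delta/D(I)$ times an arbitrary invariant of the stabilizer. The remaining sum over cosets is $\Delta$ times a linear combination of shuffles.
\end{proof}

For an acyclic quiver, the twisted trace of the full ChowHa has a particularly simple form. A point of $\Spec S^W$ is a tuple of monic polynomials $P_i(z)=\prod_r(z-x_{i,r})$ whose roots have total sum zero.

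\begin{prop}\label{p:bethe}
Let $Q$ be acyclic, and put $s_i=(-1)^{\sum_ja_{ij}d_j}\tau_i$. Then $\Spec\cB_d(t)$ is the closed subscheme of $\Spec S^W$ defined by the congruences
$$\prod_jP_j^{a_{ij}}\equiv s_i\prod_jP_j^{a_{ji}}\pmod{P_i},\qquad i\in Q_0 .$$
\end{prop}

\begin{proof}
The algebra $\cA$ is generated by its components of total dimension one. To see this, apply the tensor product decomposition \cite[Sect.~6]{FR} to a stability which takes distinct values at the vertices and increases along arrows. Its semi-stable representations are supported at single vertices, and the CoHa of one vertex without loops is generated in dimension one \cite{KS}.

Write $[f,g]=f*g-t^{|f|}g*f$. Then
$$[f_1*f_2,g]=[f_1,f_2*g]+t^{|f_1|}[f_2,g*f_1].$$
So the relations \eqref{e:comm} with $I=\{(i,r)\}$ suffice. For such $I$ we have $\Out(I)-\tau_i\In(I)=\pm F_i(x_{i,r})$, where $F_i$ is the difference of the two sides of the $i$-th congruence, and $D(I)=\pm P_i'(x_{i,r})$. The invariants of the stabilizer of $I$ are generated over $S^W$ by $x_{i,r}$. Hence the ideal of relations is generated by the elements
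$$\sum_rx_{i,r}^k\,F_i(x_{i,r})/P_i'(x_{i,r}),\qquad k\ge0.$$
By Lagrange interpolation, these generate the same ideal as the coefficients of the remainder of $F_i$ modulo $P_i$.
\end{proof}

\section{Variation of the Stability}\label{s:flat}

The ring $\cB_d(t)$ involves no stability, and it is defined over any extension field of $\C$. We show that a stability arises as the valuation of $t$. Write $\eps^\theta t=(\eps^{\theta_i}t_i)_i$, a point of $\mathbb T_d$ over $\C((\eps))$. Let $\cB[\eps]$ be the quotient of $S^W[\eps]$ by the shuffles of
$$h_I(\eps)=\Out(I)-\eps^{\theta(I)}\tau^I\In(I),\qquad\theta(I)\ge0 .$$
Its fibre at $\eps=0$ is $\cB_d^\theta(t)$, by Theorem \ref{t:taut}. Its fibre over $\C((\eps))$ is $\cB_d(\eps^\theta t)$, because the relations \eqref{e:comm} for $I$ and for $X\setminus I$ are proportional.

\begin{thm}\label{t:flat}
Let $Q$ be any quiver, $\theta$ generic and $t$ regular. Then the $\eps$-adic completion of $\cB[\eps]$ is a free $\C[[\eps]]$-module of rank $\tilde\Omega_d^\theta(1)$, with special fibre the ring $H^*(M_d,\cI_d)$.

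Consequently, the closed points of $\Spec\cB_d(\eps^\theta t)$ whose coordinates are integral over $\C[[\eps]]$ are isolated. Their number, counted with multiplicities over an algebraic closure, is $\tilde\Omega_d^\theta(1)$.
\end{thm}

\begin{proof}
Let $\cT=S[\eps]/(h_I(\eps))$ and $\cT_0=\cT/\eps\cT$. By Lemma \ref{l:abel} and Theorem \ref{t:main}, the first assertion follows once we know that $\cT_0$ is finite-dimensional and that $\cT$ is flat over $\C[\eps]$ at the points with $\eps=0$.

Suppose that $\theta(I)=0$, and that $m$ arrows leave $I$. By genericity, $m$ arrows enter $I$. So $h_I(0)$ is homogeneous, and $\cT_0$ is graded. Regularity says precisely that $\tau^I\neq(-1)^m$.

\medskip
\textbf{Step 1:} $\cT_0$ is finite-dimensional. Suppose that $x\ne0$ is a common zero of the $h_I(0)$. The level sets $I_1,\dots,I_k$ of the function $v\mapsto x_v$ are at least two in number, and none of the products $\Out(I_j)$ and $\In(I_j)$ vanishes at $x$. If $\theta(I_j)\neq0$, then one of these two products is a relation. Hence $\theta(I_j)=0$ for all $j$.

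By genericity there are equally many arrows from $I_1$ to $I_j$ as from $I_j$ to $I_1$. So $\In(I_1)=(-1)^m\Out(I_1)$ at $x$, where $m$ is the number of arrows leaving $I_1$. The relation for $I_1$ now contradicts regularity.

\medskip
\textbf{Step 2:} We lift $\cT$ to a degeneration of a lattice ideal. We may assume that $\cT_0\neq0$. Then $\hat Q$ is connected, since otherwise a component or its complement would give a non-zero constant relation in $\cT_0$. Likewise, $\theta(I)\le0$ whenever no arrow leaves $I$. By the supply--demand theorem for network flows, there are integers $w_a\ge0$ with
$$\sum_{a\text{ leaving }I}w_a-\sum_{a\text{ entering }I}w_a=\theta(I)\qquad\text{for all }I.$$

Now regard the $y_a$ as independent variables of a polynomial ring $P$. The map $P\to S$ is surjective. Its kernel is generated by $\ell$ linear forms, where $\ell$ is the first Betti number of the graph $\hat Q$. Define $R=P[\eps]/(h_I(\eps))$ by the same formulas as before, and put $R_0=R/\eps R$.

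For $\lambda\in\Z^X$, let $y^{\lambda_+}$ be the monomial in which the arrow $a:v\to v'$ has exponent $\max(0,\lambda_v-\lambda_{v'})$, and let $y^{\lambda_-}=y^{(-\lambda)_+}$. Let $L\subset P$ be the ideal generated by the binomials $y^{\lambda_+}-\tau^\lambda y^{\lambda_-}$. After rescaling the variables, it is the toric ideal of the cut lattice of $\hat Q$, so $\dim P/L=\ell$.

Modulo constants, $\lambda$ is a sum of indicator functions of nested sets $I_k$. For this decomposition,
$$y^{\lambda_+}=\prod_k\Out(I_k),\qquad y^{\lambda_-}=\prod_k\In(I_k).$$
If $y^{\lambda_+}>y^{\lambda_-}$ in a term order, then $\Out(I_k)>\In(I_k)$ for some $k$. Thus the binomials $\Out(I)-\tau^I\In(I)$ form a Gr\"obner basis of $L$ for every term order, and their initial terms are square-free.

Choose a term order refining the weight $w$. It follows that $R$ is the Gr\"obner degeneration of $P/L$ with respect to $w$. So $R$ is flat over $\C[\eps]$ by \cite[Thm.~15.17]{Ei}. The graded ring $R_0$ degenerates further to the quotient of $P$ by the square-free initial ideal of $L$. This quotient is the Stanley--Reisner ring of a regular triangulation of a convex cone of dimension $\ell$ \cite[Thm.~8.3]{St}. Such a simplicial complex is a ball or a sphere, so its Stanley--Reisner ring is Cohen--Macaulay. Hence $R_0$ is Cohen--Macaulay of dimension $\ell$.

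\medskip
\textbf{Step 3:} The ring $\cT$ is the quotient of $R$ by the $\ell$ linear forms. By Step 1 they are a homogeneous system of parameters of $R_0$, and so by Step 2 they are a regular sequence on $R_0$. Since $R$ is flat, the local criterion for flatness shows that $\cT$ is flat at the points with $\eps=0$. This proves the first assertion.

For the second, let $Y$ be the base change of $\Spec\cB[\eps]$ to $\C[[\eps]]$. It is of finite type over a complete local ring and has finite closed fibre. So $Y=Y'\sqcup Y''$, where $Y'$ is finite over $\C[[\eps]]$ and $Y''$ has empty closed fibre. The coordinate ring of $Y'$ is the completion of $\cB[\eps]$. A closed point of the generic fibre lies in $Y'$ exactly if its coordinates are integral.
\end{proof}

One stability accounts for all solutions.

\begin{cor}\label{c:can}
Suppose that the stability $\theta=\langle d,-\rangle$ is generic and that $t$ is regular for it. Filter $\cB_d(t)$ by the degree of polynomials. Then the associated graded ring is $H^*(M_d,\cI_d)$. In particular, $\dim\cB_d(t)=\tilde\Omega^\theta_d(1)$.
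\end{cor}

\begin{proof}
For this stability, $\theta(I)=\deg\Out(I)-\deg\In(I)$. So $\cB[\eps]$ is positively graded, with $\deg\eps=1$. By Theorem \ref{t:flat} and the graded Nakayama lemma, it is a free $\C[\eps]$-module of finite rank. It is therefore the Rees algebra of its fibre at $\eps=1$, which is $\cB_d(t)$.
\end{proof}

\section{Examples}\label{s:examples}

\subsection{The Three-Arrow Kronecker Quiver}

Let $Q$ have three arrows from $1$ to $2$, and take $d=(2,2)$ and $\theta=(1,-1)$. Then $M_d$ is the space $\mathbb P^5$ of plane conics, and $M_d^{\st}$ is the set of smooth conics. The only element of $\Gamma\setminus\{0,d\}$ is $p=(1,1)$. As $\chi(p,p)=-1$, regularity means that $t_1t_2=1$.

Put $\alpha=x_{1,2}-x_{1,1}$ and $\beta=x_{2,2}-x_{2,1}$, and let $\eta$ be the mean of the $x_{2,s}$ minus the mean of the $x_{1,r}$. Then $S^W=\C[\eta,\alpha^2,\beta^2]$. For $I=\{(1,1),(2,1)\}$ we have
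$$h_I=\Big(\eta+\frac{\alpha+\beta}2\Big)^3-\Big(\eta-\frac{\alpha+\beta}2\Big)^3 .$$
Its shuffles generate the ideal $(12\eta^2+\alpha^2+3\beta^2,\ 12\eta^2+3\alpha^2+\beta^2)$. So $\alpha^2=\beta^2=-3\eta^2$.

Modulo these relations, the set $I=\{(1,1)\}$ gives
$$\Out(I)=\eta^3(\eta+\alpha)^3=\eta^3(\eta^3+3\eta\alpha^2)+\alpha\eta^3(3\eta^2+\alpha^2)=-8\eta^6 .$$
The part which is odd in $\alpha$ vanishes; otherwise it would have given a relation of degree five. The dimension vector $(2,1)$ behaves in the same way, and $(2,0)$ gives a relation of degree twelve. Thus
$$\cB^\theta_d(t)=\C[\eta]/(\eta^6),$$
as Theorem \ref{t:main} requires. The same computation and Corollary \ref{c:can} give $\cB_d(t)=\C[\eta]/(8\eta^6-t_1)$. Up to normalization, this is the quantum cohomology ring of $\mathbb P^5$.

\subsection{The Segre Cubic}

Let $Q$ have six sources, each joined by one arrow to a single sink. Take $d=(1,\dots,1;2)$ and $\theta=(1,\dots,1;-3)$. Then $M_d$ parametrizes six ordered points on $\mathbb P^1$. It is the Segre cubic threefold, which has ten nodes.

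The element $t=(1,\dots,1;-1)$ is regular and invariant under $S_6$. So it defines an $S_6$-equivariant product on $\IH^*(M_d)$.

Let $\xi_i$ be the mean of the two variables at the sink minus the variable at the $i$-th source. Let $\kappa$ be one quarter of the squared difference of the variables at the sink. The relations of Theorem \ref{t:taut} in degree two are
$$\xi_i^2=\kappa,\qquad e_2(\xi_A)+e_2(\xi_B)+2\kappa=0,$$
where $A\sqcup B$ runs through the ten partitions of the sources into two triples, and $e_2$ is the second elementary symmetric polynomial. The first group of relations leaves a space of dimension $16$. The second group consists of twisted commutators, one for each node, and reduces the dimension to $6$. This agrees with the intersection Betti numbers $1,6,6,1$.

\subsection{Complete Bipartite Quivers and Rational Curves}

Let $Q$ have sources $i$ and sinks $j$, at least one of each, and one arrow from every source to every sink. Assume that all entries of $d$ are positive. Let $a$ and $b$ be the sums of the entries over the sources and over the sinks. The form $\langle-,-\rangle$ is pulled back from $\Z^2$, so $\theta=\langle d,-\rangle$ is generic.

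Choose a regular $t$ such that the numbers $s_i$ of Proposition \ref{p:bethe} are distinct, and likewise the $s_j$. The general choice made in Section \ref{s:trace} has this property. Blow up $\mathbb A^2$ in the points $(0,s_i)$ and $(s_j^{-1},0)$, and let $U$ be the complement of the strict transforms of the two axes. For each vertex $k$ there is an exceptional curve $E_k\subset U$. These are the open surfaces which occur in \cite{GPS}.

Let $\mathcal N_d$ be the functor of morphisms $\phi:\mathbb A^1\to U$ with the following properties.
\begin{itemize}
\item The composite with $U\to\mathbb A^2$ is a pair $(F,G)$ of monic polynomials of degrees $a$ and $b$.
\item The roots of $FG$ have sum zero.
\item Each scheme $\phi^{-1}(E_k)$ has degree $d_k$.
\end{itemize}
The first two conditions normalize the parametrization and the behaviour at infinity. The third fixes the class of the curve.

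\begin{thm}\label{t:rational}
The functor $\mathcal N_d$ is represented by $\Spec\cB_d(t)$. It is a finite scheme of length $\tilde\Omega_d^\theta(1)$. The associated graded of its coordinate ring is the ring $H^*(M_d,\cI_d)$.
\end{thm}

\begin{proof}
Put $F=\prod_iP_i$ and $G=\prod_jP_j$. The congruences of Proposition \ref{p:bethe} become
$$G\equiv s_i\pmod{P_i},\qquad F\equiv s_j^{-1}\pmod{P_j}.$$

Let $\phi$ be a point of $\mathcal N_d$ over an arbitrary base. On $U$, the zero scheme of the first coordinate is the disjoint union of the $E_i$. So the $\phi^{-1}(E_i)$ are open and closed in the zero scheme of $F$. They are therefore cut out by monic factors $P_i$ of $F$, of degrees $d_i$, and $G\equiv s_i$ modulo $P_i$. The same argument applies to $G$.

Conversely, suppose that the congruences hold. Since the $s_i$ are distinct and non-zero, and so are the $s_j$, the polynomials $P_k$ are pairwise comaximal. Near the zeros of $P_i$, the polynomial $F$ is a unit multiple of $P_i$, and so it generates the ideal $(F,G-s_i)$. Away from these zeros, this ideal is the unit ideal. The same holds at the sinks. As $F$ and $G$ are monic, they are not zero divisors. So $(F,G)$ lifts uniquely to the blow-up. The lift avoids the strict transforms of the axes, and the preimage of $E_k$ is cut out by $P_k$.

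These two constructions are inverse to each other. The remaining assertions follow from Corollary \ref{c:can}.
\end{proof}

\end{document}
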